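\documentclass[9pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\ol}{\overline}\nc{\wt}{\widetilde}
\nc{\Whit}{\on{Whit}}\nc{\Rep}{\on{Rep}}\nc{\Gr}{\on{Gr}}\nc{\Bun}{\on{Bun}}
\nc{\Conf}{\on{Conf}}\nc{\IC}{\on{IC}}\nc{\CT}{\on{CT}}\nc{\Sym}{\on{Sym}}
\nc{\Shv}{\on{Shv}}\nc{\Hom}{\on{Hom}}\nc{\hgt}{\on{ht}}\nc{\Av}{\on{Av}}
\nc{\CHom}{\mathcal{H}om}\nc{\ind}{\mathbf{ind}}\nc{\Bt}{\wt{\Bun}}
\nc{\ix}{{\infty\cdot x}}\nc{\gen}{{\on{gen}}}\nc{\ren}{{\on{ren}}}
\nc{\sot}{\overset{!}\otimes}\nc{\tbox}{\,\wt\boxtimes\,}
\nc{\F}{\mathcal F}\nc{\G}{\mathcal G}\nc{\K}{\mathcal K}\nc{\I}{\mathcal I}
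\nc{\M}{\mathcal M}\nc{\N}{\mathcal N}\nc{\Y}{\mathcal Y}\nc{\Z}{\mathcal Z}
\nc{\CP}{\mathcal P}\nc{\CS}{\mathcal S}\nc{\T}{\mathcal T}\nc{\CO}{\mathcal O}
\nc{\CH}{\mathcal H}\nc{\X}{\mathcal X}\nc{\Q}{\mathcal Q}\nc{\R}{\mathcal R}
\nc{\bA}{\mathbf A}\nc{\bB}{\mathbf B}\nc{\bD}{\mathbf D}
\nc{\fL}{\mathfrak L}\nc{\fu}{\mathfrak u}\nc{\e}{\mathsf e}\nc{\la}{\lambda}

\begin{document}
\title[The parabolic ``small'' FLE]{Metaplectic Whittaker category and Levi
subgroups:\\ the parabolic ``small'' FLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{The ``small'' FLE}

\sssec{}
Let $G$ be a reductive group with a geometric metaplectic datum. Let $q$ be the
quadratic form of the datum, and $H\supset T_H$ the metaplectic dual group with its
Cartan subgroup. Hecke functors make $\Rep(H)$ act on the twisted Whittaker category
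$\Whit_q(G)$ of the affine Grassmannian. Gaitsgory and Lysenko
\cite[Theorem 19.2.5]{GL} construct an equivalence
\begin{equation}\label{e:GL}
\Whit_q(G)\underset{\Rep(H)}\otimes\Rep(T_H)\simeq
\Omega_q^{\on{small}}\on{-FactMod}^\ren,
\end{equation}
the ``small'' fundamental local equivalence (FLE). It comes from a Jacquet functor
from $G$ to its Cartan subgroup.

\sssec{}
The identification of the algebra in \eqref{e:GL} with an intersection cohomology
sheaf rests on \cite{Ly3}, which needs the orders of the $q(\alpha_i)$ to be large.
Gaitsgory \cite{Ga4} later obtained it for all $q$ that avoid small torsion. Yang
\cite{Ya} proved an analog of \eqref{e:GL} for affine flags and the mixed quantum
group. Work of Gaitsgory and Hayash on the factorizable FLE is reported in
\cite{Bog}. These results all use factorization algebras attached to the torus.
Campbell, Dhillon and Raskin \cite{CDR} proved the FLE at a point, for good levels,
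by Soergel's methods.

\ssec{The present work: an arbitrary Levi subgroup}

\sssec{}
We replace the torus by any Levi subgroup. Let $P$ be a standard parabolic with Levi
$M$, and let $M_H\subset H$ be the corresponding Levi. We construct a factorization
algebra $\Omega_{q,P}$ in the twisted Whittaker category of $M$, and prove:

\begin{thm}\label{t:intro}
For every $P$ and every geometric metaplectic datum, degenerate or not, the Jacquet
functor induces a t-exact equivalence
$$\Whit_q(G)\underset{\Rep(H)}\otimes\Rep(M_H)\simeq
\Omega_{q,P}\on{-FactMod}(\Whit_q(M))^\ren.$$
\end{thm}

The precise form is Theorem \ref{t:main}. For $P=B$ the algebra is the one denoted
$'\Omega_q^{\on{small}}$ in \cite[Sect.~18.2]{GL}. So this case is \eqref{e:GL},
with a new proof and with no condition on $q$, provided that the algebra is given its
geometric definition. For $B\neq P\neq G$ we know of no earlier result of this kind.

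\sssec{}
The quantum group picture suggests the following reading, which we do not use. The
left-hand side consists of modules over a quantum group that is ``big'' along $M$ and
``small'' in the other directions. The right-hand side describes it as the double of
the small nilradical relative to the big quantum Levi.

\sssec{}
We prove an equivalence of DG categories at a marked point. We do not treat it as an
equivalence of factorization categories, and we do not identify $\Omega_{q,P}$ in
terms of quantum groups. See also the hypothesis on the characteristic in
Sect.~\ref{sss:conv}.

\ssec{The method}

\sssec{}
The proof in \cite{GL} constructs baby Verma objects and computes their images. We
compare Hom complexes directly. Let $\la$ be a dominant character of $M_H$, and
$V^\la$ the corresponding irreducible $H$-module. On the left-hand side, the complex
of maps between objects induced from $\F_1,\F_2\in\Whit_q(G)$ is approximated, as
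$\la$ grows, by
$$\CHom(\F_1\star V^\la,\F_2\star V^\la).$$
This complex is filtered by the parabolic semi-infinite strata. On the right-hand
side there is a filtration by the degree at the marked point. Each pair of
subquotients agrees for $\la$ large (Theorem \ref{t:fibers}). A degree estimate,
uniform in $\la$, allows us to pass to the limit.

\sssec{}
Several ingredients are borrowed. The cleanness argument of Sect.~\ref{s:Whit} is
Raskin's \cite{Ra}, and the local-to-global theorem at a fixed point is Gaitsgory's
\cite{Ga3}. The Hecke property of the parabolic IC sheaf and its restrictions to
strata come from \cite{BG,BFGM} and, in the twisted case, from Lysenko \cite{Ly2}.
Proposition \ref{p:transv} does the job that Campbell's theorem \cite{Ca} does in
\cite{GL}. Approximating the semi-infinite IC sheaf by translates of spherical
sheaves is Gaitsgory's idea \cite{Ga2}; see \cite{DL,RS} for untwisted parabolic
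versions, and \cite{ABBGM} for a precursor.

\ssec{Organization of the text}
Sects.~\ref{s:Whit} and \ref{s:IC} contain geometric preliminaries. In
Sect.~\ref{s:Jacquet} we construct the functor and state the theorem.
Sect.~\ref{s:approx} contains the approximation and the degree estimate, and
Sect.~\ref{s:proof} the proof of the theorem.

\ssec{Conventions}

\sssec{}\label{sss:conv}
Unexplained notation is that of \cite{GL}, cited in its version of March 2019. The
curve $X$ is complete, over an algebraically closed field $k$, with a marked point
$x$. Sheaves are ind-constructible $\ell$-adic sheaves if $\on{char}(k)>0$, and
ind-holonomic D-modules otherwise. We inherit from \cite{Ly2} the hypothesis that
$2\check h$ is invertible in $k$, for the dual Coxeter number $\check h$ of each
simple factor. It enters only through the results quoted from \cite{Ly1,Ly2}.

We take $[G,G]$ simply connected. This loses nothing. Both sides of Theorem
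\ref{t:intro} split into summands indexed by $\pi_1(G)$, and each summand also occurs
for a central extension of $G$ by a torus with simply connected derived group.

\sssec{}
Gerbes and the twist by $\omega^\rho$ are omitted from the notation. Verdier duality
$\mathbb D$ inverts both the gerbe and the Whittaker character $\chi$. Restrictions
and fibers are taken in the !-sense unless stated otherwise. We write $\Gr^\mu$,
$S^\mu$, $S^{-,\mu}$ for the orbits of $t^\mu\in\Gr$ under $\fL^+(G)$, $\fL(N)$,
$\fL(N^-)$, and set $|\mu|=\langle\mu,\check\rho\rangle$. The dimension estimates of
\cite{MV} are used freely.

We write $\F\star V$ for the action of $V\in\Rep(H)$, and $\IC^\la$ for the spherical
sheaf of $V^\la$. The t-exact constant term functor $\CT$ from spherical sheaves for
$G$ to those for $M$ is monoidal by fusion. Under metaplectic Satake it is
restriction from $H$ to $M_H$ \cite[Sect.~9]{GL1}.

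\sssec{}
Let $N_P,N_P^-$ be the unipotent radicals of $P,P^-$, and $N_M=N\cap M$. The
components $\Gr_M^\theta$ of $\Gr_M$ are indexed by $\theta\in\pi_1(M)$. This group is
ordered by the images of the simple coroots outside $M$. We write $\bar\mu$ for the
image of a coweight $\mu$, and $\hgt=\langle-,2\check\rho-2\check\rho_M\rangle$.

Let $\Lambda_P$ be the set of dominant $\la\in\Lambda^\sharp$ orthogonal to the roots
of $M$. Such a $\la$ defines a one-dimensional $M_H$-module $\e^\la$, which is a
summand of $V^\la$ of multiplicity one. We call $\la$ \emph{deep} if its values on
the simple roots outside $M$ are sufficiently large.

\section{The Whittaker category with moving points}\label{s:Whit}

Factorization is visible in the local model of the Whittaker category, and Verdier
duality in the global one. We need both for $M$, over a configuration space, so this
section compares them in families. Here $G$ stands for any reductive group.

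\ssec{Statement}

\sssec{}\label{sss:Whit def}
Let $S$ be a scheme of finite type and $E\subset S\times X$ a relative effective
divisor with non-empty fibers. Let $\Gr_S$ and $\fL(N)_S$ be the Grassmannian and the
loop group along $E$. Let $\Y_S$ classify $G$-bundles with a Drinfeld $N$-structure
having poles along $E$. There is a forgetful map $\pi:\Gr_S\to\Y_S$.

The category $\Whit(\Gr_S)$ consists of $(\fL(N)_S,\chi)$-equivariant sheaves. The
category $\Whit(\Y_S)$ consists of sheaves that are $\chi$-equivariant under
modifications of the $N$-bundle at non-degenerate points $y'\notin E$; see
\cite[Sect.~2]{Ga1}. Since $N(X-E-y')$ is dense in $\fL(N)_S$, the functor $\pi^!$
sends the second category to the first.

\begin{prop}\label{p:loc glob}
The functor $\pi^!:\Whit(\Y_S)\to\Whit(\Gr_S)$ is an equivalence.
\end{prop}

\ssec{A cleanness lemma}

\sssec{}
For $n\geq1$, let $G_n$ be the twist of $G$ by the $T_{\on{ad}}$-bundle
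$\omega^\rho(n\rho\cdot E)$. Inside its arc group along $E$, let $N_n$ be the
intersection with $\fL(N)_S$, and let $K_n$ be the normal subgroup of arcs trivial on
$nE$. The simple root lines of $G_n$ are $\omega(nE)$. Hence $\chi$ extends from
$N_n$ to a character of $J_n=N_nK_n$ that is trivial on $K_n$.

Let $\ol\N_n$ classify a $G_n$-torsor with a Drinfeld structure without poles,
together with a modification of it along $E$ into a $G$-bundle. Forgetting the torsor
gives an ind-proper map $a:\ol\N_n\to\Y_S$. Let $j:\N_n\to\ol\N_n$ be the open locus
where the Drinfeld structure is non-degenerate. Then
\begin{equation}\label{e:Nn}
\N_n\underset{\Y_S}\times\Gr_S=\fL(N)_S\overset{N_n}\times\Gr_S,
\end{equation}
and $\N_n$ is the quotient of this space by $N(X-E)$. A constructible
$(J_n,\chi)$-equivariant sheaf $\G$ on $\Gr_S$ therefore defines a twisted product
$\chi\tbox\G$ on both spaces.

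\begin{lem}\label{l:clean}
The map $j_!(\chi\tbox\G)\to j_*(\chi\tbox\G)$ is an isomorphism, both on $\ol\N_n$
and on $\ol\N_n\times_{\Y_S}\Gr_S$.
\end{lem}

\begin{proof}
The cone lives on the boundary and has two equivariance properties. It is Whittaker.
It is also equivariant, with trivial character, for the twist of $K_n$ by the
$G_n$-torsor, which acts by changing the modification.

At a boundary point the Drinfeld structure has a defect
$0\neq\beta\in\Lambda^{\on{pos}}$ at some $y\in X$. Choose $i$ with
$\langle\beta,\check\alpha_i\rangle>0$. Consider the unipotent automorphisms of the
saturated $B$-bundle that are trivial on $nE$. In the global case we take them over
$X-y'$ for a general $y'$, and in the local case over the formal neighborhood of $E$.
Near $y$, their $\check\alpha_i$-components are sections of
$\omega(\langle\beta,\check\alpha_i\rangle y)$, so they can have any residue at $y$.
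Thus $\chi$ is non-trivial on this group; globally, use the residue theorem.

This group acts on the space of modifications of our torsor. The restriction of the
cone to that space is equivariant for it against both $\chi$ and the trivial
character. So the restriction is zero.
\end{proof}

\ssec{Proof of Proposition \ref{p:loc glob}}

\sssec{}
Set $C(\G)=a_*j_!(\chi\tbox\G)$. The group $N(X-E)$ is ind-unipotent, so pullback
from $\N_n$ to \eqref{e:Nn} is fully faithful. For $A\in\Whit(\Y_S)$ this gives
$$\CHom(C(\G),A)=\CHom(\G,\pi^!A)=\CHom(\Av_!\G,\pi^!A),$$
where $\Av_!$ is Whittaker averaging. So the left adjoint of $\pi^!$ sends $\Av_!\G$
to $C(\G)$. The unit $\Av_!\G\to\pi^!C(\G)$ is the direct image of the map
$j_!\pi^!\to\pi^!j_!$ evaluated on $\chi\tbox\G$. It is an isomorphism by Lemma
\ref{l:clean} and base change for $j_*$.

\sssec{}
The objects $\Av_!\G$ generate $\Whit(\Gr_S)$. Indeed, for any constructible $\G_0$
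and $n$ large, $J_n\cap\fL(B^-)_S$ acts trivially on the support of $\G_0$. The
!-average of $\G_0$ along $(N_n,\chi)$ is then $(J_n,\chi)$-equivariant.

Thus $\pi^!$ has a fully faithful left adjoint. It is also conservative: the
stabilizer argument above kills Whittaker sheaves at points with a defect off $E$,
and all other points lie in the image of $\pi$. \qed

\begin{cor}\label{c:baby}
For $E=x$, a shift of $\Av_!$ is a t-exact equivalence
$\Shv(\Gr)^{J_1,\chi}\to\Whit_q(G)$.
\end{cor}

\begin{proof}
The group $J_1$ is the conjugate by $t^{-\rho}$ of the unipotent radical of the
Iwahori subgroup. Its orbits that carry equivariant sheaves are the $N_1t^\mu$ with
$\mu$ dominant. As a !-pushforward, $\Av_!$ sends the standard objects to the
$W^{\mu,!}$. By Lemma \ref{l:clean} it is also a $*$-pushforward, so it sends the
costandard objects to the $W^{\mu,*}$. Both pairs of families generate, and the Hom
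complexes from standards to costandards agree.
\end{proof}

\section{The metaplectic parabolic IC sheaf}\label{s:IC}

This section collects the properties of the kernel of the Jacquet functor.

\ssec{Restriction to strata}

\sssec{}
Let $\Bt$ be Drinfeld's compactification of $\Bun_{P^-}$ \cite{BG}. It classifies a
$G$-bundle $\CP_G$, an $M$-bundle $\CP_M$, and Pl\"ucker maps
$\kappa^-:\mathcal V_{\CP_G}\to(\mathcal V_{N_P^-})_{\CP_M}$ for $G$-modules
$\mathcal V$. Allowing poles at $x$ gives $\Bt_\ix$. The gerbe
$(\mathcal G^G)^{-1}\otimes\mathcal G^M$ is trivialized over $\Bun_{P^-}$. Let $\IC$
be the intermediate extension to $\Bt$ of the constant perverse sheaf.

Let $\mathsf H_M$ classify two $M$-bundles with a generic isomorphism that is regular
off $x$ on every $\mathcal V_{N_P^-}$. Saturating $\kappa^-$ stratifies $\Bt_\ix$ by
the components of $\Bun_{P^-}\times_{\Bun_M}\mathsf H_M$.

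\sssec{}
Let $\fu=\oplus_k\fu_k$ be the nilradical of the parabolic of $H$ with Levi $M_H$,
decomposed into irreducible $M_H$-modules. Let $\beta_k\in\pi_1(M)$ be the degree of
$\fu_k$. For $\mathbf n=(n_k)$, form over $\prod_kX^{(n_k)}$ the symmetrized fusion
product of the spherical sheaves of the $\fu_k$. Let $\mathcal L_{\mathbf n}$ be its
direct image under the finite map to $\mathsf H_M$.

\begin{thm}[{\cite[Sect.~4]{BFGM}, \cite[Corollary 5.1]{Ly2}}]\label{t:strata}
The $*$-restriction of $\IC$ to the stratum of total defect $\beta$ is the perversely
normalized pullback from $\mathsf H_M$ of
$$\bigoplus_{\sum n_k\beta_k=\beta}\mathcal L_{\mathbf n}[\textstyle\sum n_k].$$
For the !-restriction the shifts are $[-\sum n_k]$.
\end{thm}

Lysenko treats simple simply connected groups. This suffices: the singularities
depend only on $[G,G]$, and on each simple factor the datum is a power of the
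determinant gerbe \cite[Sect.~3]{GL1}. The D-module case follows by Riemann--Hilbert.

\ssec{The Hecke property}

\sssec{}
Spherical perverse sheaves $\CS$ for $G$ and $\T$ for $M$ act on sheaves on
$\Bt_\ix$ by modifying $\CP_G$ and $\CP_M$ at $x$. We write $\CS\star\I\star\T$. The
actions are oriented so that, as a kernel, this object means ``convolve with $\CS$,
apply $\I$, convolve with $\T$''. The \emph{good part} of a stratum is the locus with
no defect off $x$. It is a fibration over $\Bun_{P^-}$ with fiber $\Gr_M^\theta$.

\begin{prop}\label{p:Hecke}
The object $\CS\star\IC\star\T$ is perverse. It is the direct sum of the intermediate
extensions of $\IC_{\Bun_{P^-}}\tbox(\CT(\CS)\star\T)$ from the good parts of the
strata. The resulting isomorphisms
$$h_\CS:\CS\star\IC\simeq\IC\star\CT(\CS)$$
are compatible with convolution in $\CS$.
\end{prop}

\begin{proof}
We adapt \cite[Sect.~4]{BG}. Restrict to a stratum, and stratify the Hecke
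correspondence by the defect $\beta$ at its other end. By Theorem \ref{t:strata},
$\IC$ is constant along $\fL(N_P^-)$-directions. Integrating them out replaces $\CS$
by $\CT(\CS)$. So the piece indexed by $\beta$ contributes the convolution on
$\mathsf H_M$ of $\CT(\CS)$, of the $\mathcal L_{\mathbf n}[-\sum n_k]$, and of $\T$.

Fusion products are perverse. Hence this contribution lies in positive degrees unless
$\beta=0$, when it is $\CT(\CS)\star\T$ on the good part. The dual estimates hold for
$*$-restrictions, so the object is perverse. It is semisimple by the decomposition
theorem. A semisimple perverse sheaf is canonically the sum of the intermediate
extensions of the $H^0$ of its restrictions to strata.

The same construction applies to a fusion product at two moving points $x_1,x_2$. We
can compare it there with the composite of $h_{\CS_1}$ at $x_1$ and $h_{\CS_2}$ at
$x_2$. The two maps agree for $x_1\neq x_2$. Their target is the intermediate
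extension from that locus, so they agree everywhere. Now restrict to $x_1=x_2=x$.
\end{proof}

\ssec{Transversality}

\sssec{}
Take $E=x$ in Sect.~\ref{s:Whit} and write $\Y_G$ for $\Y_S$. Let $\N_P$ be the fiber
of $\N_1$ over the trivial $N_M$-bundle. Let $\X$ be $\Y_G$ or $\N_P$. Its points
carry a generic $P$-reduction. The superscript ``gen'' denotes the open locus where
this reduction is generically transversal to the $P^-$-reduction.

Let $A$ be a locally constructible complex on $\X$ that is $\chi$-equivariant under
$N_P$-modifications at non-degenerate points. Let $\I=\IC\star\T$, with $\T$
supported on one component, and let $d=\dim\Bun_G$.

\begin{prop}\label{p:transv}
On $(\X\times_{\Bun_G}\Bt_\ix)^\gen$ the canonical map
$$A\overset*\otimes\I[-d]\to A\sot\I[d]$$
of \cite[Sect.~21.1]{GL} is an isomorphism. If $A$ is perverse, then $A\sot\I[d]$ is
perverse and is the intermediate extension from the preimage of the good part.
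\end{prop}

\begin{proof}
For a coweight $\nu$, consider the correspondence that modifies the $P^-$-bundle at a
moving non-degenerate point $y\neq x$, by the double coset of $t^\nu$ under
$\fL^+(P^-)$. Both of its projections to $\Bt_\ix$ are smooth. The two pullbacks of
$\I$ agree up to a shift, since they are intermediate extensions of the same sheaf.

Let $\R_2$ be a composite of such correspondences. Let $\R_1$ be a correspondence on
$\X$ given by $N_P$-modifications with bounded poles. Its projections are also
smooth, and the two pullbacks of $A$ differ by a local system of rank one.

Fix a point $z$ of the fiber product. Follow a modification of type $\nu$ at $y$ by
one of type $-\nu$ at $y'$, and consider the point where $y'=y$ and the second undoes
the first. Varying the second modification, including $y'$, deforms $\CP_G$ by the
classes of $\on{Ad}_{t^\nu}(\mathfrak p^-[\![t]\!])$ and of $\nu t^{-1}$ in
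$H^1(X,\mathfrak g_{\CP_G})$. As $\nu$ varies, these classes span a space containing
the image of $t^{-1}\mathfrak p^-$. The $N_P$-modifications supply
$t^{-1}\mathfrak n_P$.

At a general $y$ we have $\mathfrak n_P+\mathfrak p^-=\mathfrak g$. Simple poles at
sufficiently many points span $H^1(X,\mathfrak g_{\CP_G})$. So we can choose
$\R_1,\R_2$ such that, at the identity point over $z$, the target map
$\R_1\times\R_2\to\Bun_G\times\Bun_G$ is transversal to the diagonal along the fiber
of the source map.

Near that point, $\R_1\times_{\Bun_G}\R_2$ is then smooth over $\X\times\Bt_\ix$ via
the source. It is also smooth over $\X\times_{\Bun_G}\Bt_\ix$ via the target. On this
chart both tensor products become smooth pullbacks of $A\boxtimes\I$, up to a local
system, and the canonical map becomes the purity isomorphism. Both assertions follow.
\end{proof}

\section{The Jacquet functor and the statement of the main theorem}\label{s:Jacquet}

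We define the target category, construct the functor, and equip it with its
factorization and Hecke structures.

\ssec{Factorization modules in the Whittaker category of $M$}

\sssec{}
Let $\Conf$ be the space of divisors on $X$ colored by negative elements of
$\pi_1(M)$. In $\Conf_\ix$ the coefficient at $x$ is arbitrary. Let $\Gr_{M,\Conf}$
classify $D\in\Conf$ and an $M$-bundle trivialized off $D$, such that the induced
modification for $M/[M,M]$ is $D$. Define $\Gr_{M,\Conf_\ix}$ in the same way, with a
trivialization off $D\cup x$. These are a factorization space and a module space over
it.

Let $\Omega$ be a factorization algebra on $\Gr_{M,\Conf}$ that is
$(\fL(N_M),\chi)$-equivariant. We let
$$\bB=\Omega\on{-FactMod}(\Whit_q(M))$$
be the category of factorization $\Omega$-modules on $\Gr_{M,\Conf_\ix}$, in the sense
of \cite[Sects.~3, 5]{GL}, whose underlying sheaf is $(\fL(N_M),\chi)$-equivariant.

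\sssec{}\label{sss:filt}
Stratify $\Conf_\ix$ by the coefficient $\theta$ at $x$. Restrictions and extensions
along unions of strata preserve equivariance. They commute with \'etale pullback and
with external products. Hence they act on $\bB$, as in \cite[Sect.~5.3]{GL}. On a
stratum no other point meets $x$, so the category of modules there is
$\bB_\theta=\Whit(\Gr_M^\theta)$.

We obtain functors $i_\theta^!,i_\theta^*:\bB\to\bB_\theta$, given by the two
restrictions to the fiber over $\theta\cdot x$. Let $R_m\to\on{Id}\to L_m$ be the !-
and $*$-restrictions to the closed locus $\hgt(\theta)\leq m$. For $\M_1,\M_2\in\bB$,
the filtration $m\mapsto\CHom(\M_1,R_m\M_2)$ has subquotients
\begin{equation}\label{e:gr}
\prod_{\hgt(\theta)=m}\CHom(i_\theta^*\M_1,i_\theta^!\M_2).
\end{equation}
It is complete as $m\to-\infty$, because the $i_\theta^!$ are jointly conservative
and commute with limits.

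\sssec{}
Call $\M\in\bB$ coconnective if all $i_\theta^!\M$ are. For an $M$-dominant $\mu$,
let $\M^{\mu,!*}$ be the intermediate extension of the irreducible object
$W_M^{\mu,!*}\in\bB_{\bar\mu}$. That is:
\begin{itemize}
\item it is supported on $\theta\leq\bar\mu$, and restricts to $W_M^{\mu,!*}$ for
$\theta=\bar\mu$;
\item for $\theta\neq\bar\mu$, its image under $i^!_\theta$ lies in degrees $>0$, and
its image under $i^*_\theta$ in degrees $<0$.
\end{itemize}
Such an object is unique by \eqref{e:gr}; its existence will also follow from
Sect.~\ref{ss:irred}. Let $\bB^\ren$ be the ind-completion of the stable subcategory
generated by the $\M^{\mu,!*}$. Its connective part is generated by these objects.
For $P=B$ this is the renormalization of \cite[Sect.~19.1]{GL}.

\ssec{The functor}

\sssec{}
Let $\Y_M$ be the global counterpart of $\Gr_{M,\Conf_\ix}$, as in
Sect.~\ref{sss:Whit def}, and set
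$$\Z=(\Y_G\underset{\Bun_G}\times\Bt_\ix)^\gen.$$
Composing the two systems of Pl\"ucker maps, for the dominant characters of $M$,
gives a divisor $D\in\Conf_\ix$. Off $D\cup x$ the $P$- and $P^-$-reductions are
non-degenerate and transversal. There $\CP_G$ is induced from $\CP_M$, and the
Drinfeld $N$-structure amounts to a Drinfeld $N_M$-structure on $\CP_M$.

This defines a map $\mathsf v:\Z\to\Y_M$. It is ind-proper, since its fibers are cut
out by closed conditions in the space of modifications of a $G$-bundle along
$D\cup x$.

\sssec{}
We identify global and local Whittaker categories by $\pi^!$, shifted by the
dimension of $\Bun_N^{\omega^\rho}$, resp.\ $\Bun_{N_M}^{\omega^\rho}$. For
$\F\in\Whit_q(G)$ and $\I=\CS\star\IC\star\T$ put
$$\Phi(\F,\I)=\mathsf v_*(\F\sot\I)[d],\qquad\Phi(\F)=\Phi(\F,\IC).$$
These sheaves are Whittaker for $M$. Indeed, an $N_M$-modification off $D\cup x$ is
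at once an $N$-modification and a $P^-$-modification. The same formula without the
marked point, applied to the vacuum, defines a sheaf $\Omega_{q,P}$ on
$\Gr_{M,\Conf}$. For $P=B$ these are the objects of \cite[Sect.~20.3]{GL}.

Base change and Proposition \ref{p:Hecke} give
\begin{equation}\label{e:Hecke Phi}
\Phi(\F\star\CS)\simeq\Phi(\F,\CS\star\IC)\simeq\Phi(\F,\IC\star\CT(\CS))
\simeq\Phi(\F)\star\CT(\CS).
\end{equation}

\begin{lem}\label{l:dual}
On compact objects of $\Whit_q(G)$, the functor $\Phi$ to sheaves on $\Y_M$ commutes
with $\mathbb D$. For $\la\in\Lambda_P$, duality exchanges the inclusion and the
projection
$$\Phi(\F)\star\e^\la\to\Phi(\F\star V^\la)\to\Phi(\F)\star\e^\la,$$
up to a non-zero scalar on each connected component.
\end{lem}

\begin{proof}
The first claim follows from Proposition \ref{p:transv} and the properness of
$\mathsf v$ on supports. The canonical map in that proposition commutes with proper
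direct images (cf.\ \cite[Sect.~22.4]{GL}). So duality is compatible with the outer
isomorphisms in \eqref{e:Hecke Phi}. Finally, on each component $\IC\star\e^\la$ is
irreducible and has multiplicity one in the semisimple sheaf $\IC^\la\star\IC$.
\end{proof}

\ssec{Factorization and Hecke enhancement}

\sssec{}
Let $\F$ be a compact object of the heart. By Corollary \ref{c:baby} it comes from a
perverse $(J_1,\chi)$-equivariant sheaf $\G$. By Lemma \ref{l:clean} and base change,
the local version of $\Phi(\F,\I)$ is, up to the normalizing shift, the direct image
of $(\chi\tbox\G)\sot\I$ from
$$\CH=\N_1\underset{\Y_G}\times\Z\underset{\Y_M}\times\Gr_{M,\Conf_\ix}.$$
On $\CH$ all bundles are trivialized off $D\cup x$, so it is a factorization module
space.

The group $\fL(N_M)$ acts on $\CH$. It is transitive on the induced $N_M$-bundles
with their trivializations, and the fiber over the trivial one is
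$$\CH'=(\N_P\underset{\Bun_G}\times\Bt_\ix)^\gen.$$
So our equivariant sheaf on $\CH$ is induced from its restriction to $\CH'$, in a way
compatible with factorization.

\sssec{}
By Proposition \ref{p:transv}, the normalized restriction to $\CH'$ is a direct sum
of intermediate extensions from good parts. On a good part it is built from $\chi$,
$\G$ and a spherical sheaf at $x$, so it factorizes tautologically. Intermediate
extension commutes with external products and \'etale pullback. Hence the
factorization isomorphisms extend uniquely. They are coherent, being maps of perverse
sheaves.

The same argument applies without the marked point. Taking direct images, we obtain a
factorization algebra structure on $\Omega_{q,P}$ and a module structure on
$\Phi(\F,\I)$. From now on $\Omega=\Omega_{q,P}$.

\sssec{}
The isomorphisms \eqref{e:Hecke Phi} respect these structures. The outer two come
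from proper direct images along Hecke correspondences at $x$, which are maps of
module spaces. The middle one is determined on the good parts, where it involves only
the data at $x$.

So $\Phi$ is a functor from the compact objects of $\Whit_q(G)^\heartsuit$ to $\bB$.
It is linear over finite-dimensional $H$-modules, and takes short exact sequences to
fiber sequences. The category of compact objects of $\Whit_q(G)$ is the bounded
derived category of this highest weight category \cite[Sect.~6.3]{GL}. By the
universal property of the latter \cite[Sect.~7.4]{BCKW}, $\Phi$ extends to a
$\Rep(H)$-linear functor $\Whit_q(G)\to\bB$. We obtain a $\Rep(M_H)$-linear functor
$$\Phi^{\on{Hecke}}:\bD:=\Whit_q(G)\underset{\Rep(H)}\otimes\Rep(M_H)\to\bB.$$
Let $\ind:\Whit_q(G)\to\bD$ be the tautological functor, and give $\bD$ the
t-structure of \cite[Sect.~10.1]{GL}.

\ssec{Statement of the theorem}

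\begin{thm}\label{t:main}
The functor $\Phi^{\on{Hecke}}$ is fully faithful on compact objects, and induces a
t-exact equivalence $\bD\simeq\bB^\ren$.
\end{thm}

\section{Approximation of the semi-infinite IC sheaf}\label{s:approx}

We show that the restriction of $\IC$ to the affine Grassmannian at $x$ agrees, on
any bounded region, with a translate of a spherical sheaf.

\ssec{The sheaf $\K$}

\sssec{}
Fix a $T$-bundle on $X$, trivialized near $x$, and let $\CP_M$ be the induced bundle.
Put $O=\fL(N_P^-)\cdot1\subset\Gr$. Its closure $\ol O$ maps to $\Bt$ by modifying
$\CP_G$ at $x$. Let $\K$ be the pullback of $\IC$, shifted so that $\K|_O=\omega_O$.
It is $T$-equivariant, and $\fL(N_P^-)$-equivariant by the argument in
Sect.~\ref{sss:Whit def}. Everything below holds for every choice of the $T$-bundle,
which we omit from the notation.

By base change, for $t^\mu\in\Gr_M$ we have
\begin{equation}\label{e:fiber}
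(i^!_{\bar\mu}\Phi(\F))_{t^\mu}=\Gamma(\Gr,\F\sot t^\mu\K)[\hgt(\mu)].
\end{equation}
For a coweight $\nu$, let $F_\nu$ be the functor $\Gamma(S^\nu,-|_{S^\nu})$.

\begin{lem}\label{l:K}
{\em(a)} $\K|_{\Gr_M}$ is lisse along $\fL^+(M)$-orbits.

{\em(b)} $F_\nu(\K)$ lies in degree $-2|\nu|$, and has the dimension of the weight
space $\Sym(\fu)(\nu)$.

{\em(c)} For $P=B$ there is $\epsilon>0$ such that $\K_{t^\nu}$ lies in degrees
$\geq-2|\nu|+\epsilon|\nu|$ for all $\nu$.
\end{lem}

\begin{proof}
The restriction of $\mathcal L_{\mathbf n}[\sum n_k]$ to the fiber over $x$ is the
spherical perverse sheaf of $\otimes_k\Sym^{n_k}(\fu_k)$. By Theorem \ref{t:strata},
$\K|_{\Gr_M^\beta}[-\hgt(\beta)]$ therefore corresponds to the degree $\beta$ part of
$\Sym(\fu[-2])$. This gives (a) and (c).

For (b), pull $\IC$ back to the Zastava stack $(\Bun_P\times_{\Bun_G}\Bt)^\gen$. The
!- and $*$-pullbacks agree up to a shift, by the proof of Proposition
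\ref{p:transv}. The center of $M$ contracts this stack onto its section in
$\mathsf H_M$. By the contraction principle \cite[Sect.~5]{BFGM}, the direct image to
$\mathsf H_M$ is the $*$-restriction described in Theorem \ref{t:strata}.

Take the fiber over $x$. We find that the direct image of $\K$ along
$\fL(N_P)\Gr_M^\beta\to\Gr_M^\beta$, shifted by $[-\hgt(\beta)]$, is the perverse
sheaf of the degree $\beta$ part of $\Sym(\fu)$. Now apply the weight functors of $M$.
\end{proof}

\ssec{The approximation}

\sssec{}
For $\la\in\Lambda_P$ put $\K_\la=t^\la\IC^{-w_0(\la)}[2|\la|]$, formed for the
inverse gerbe. The projection $\IC^\la\star\IC\to\IC\star\e^\la$ restricts to a map
$(t^\la\K)\star\IC^{-w_0(\la)}[2|\la|]\to\K$. Precomposing with $\delta_1\to\K$ gives
a $T$-equivariant map
$$s_\la:\K_\la\to\K.$$
It is an isomorphism on the fiber at $1$, because
$t^\la\ol O\cap\ol{\Gr}{}^\la=\{t^\la\}$.

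Put $U_\la=\on{Ad}_{t^\la}(\fL^+(N_P^-))$. The support of $\K_\la$ is the closure of
$O_\la=U_\la\cdot1$, and it meets $S^{-,0}$ exactly in $O_\la$. On $O$, the map
$s_\la$ is a non-zero multiple of the trace map $\omega_{O_\la}\to\omega_O$.

\begin{lem}\label{l:inj}
$F_\nu(\K_\la)$ lies in degree $-2|\nu|$ and has dimension $\dim V^\la(\la-\nu)$. The
map $F_\nu(s_\la)$ is injective.
\end{lem}

\begin{proof}
The first claim is metaplectic Satake. The complement of $O_\la$ in the support
contributes to $F_\nu(\K_\la)$ only in degrees $>-2|\nu|$. For the smaller spherical
orbits this is the strict estimate for an IC sheaf. The rest of the complement lies
in the $S^{-,\nu'}$ with $\nu'>0$, and $\dim(S^\nu\cap S^{-,\nu'})<|\nu|$.

So $F_\nu(\K_\la)$ injects into the twisted Borel--Moore homology of $S^\nu\cap O_\la$
in degree $2|\nu|$. This group injects into that of $S^\nu\cap O$, since
$S^\nu\cap O_\la$ is closed there and $\dim(S^\nu\cap O)\leq|\nu|$. The composite
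factors through $F_\nu(s_\la)$.
\end{proof}

\begin{prop}\label{p:stab}
For a subscheme $Y\subset\Gr$ of finite type, $s_\la|_Y$ is an isomorphism for all
deep $\la$.
\end{prop}

\begin{proof}
The scheme $Y\cap\ol O$ meets finitely many strata $\fL(N_P^-)\Gr_M^\beta$. Say that
all of them have $\hgt(\beta)\leq m$. Enlarge $Y$ so that it contains the schemes of
finite type
$$Y_\beta=\ol O\cap\fL(N_P)\Gr_M^\beta,\qquad\hgt(\beta)\leq m.$$
Take $\la$ so deep that:
\begin{itemize}
\item $Y\cap\fL(N_P^-)\Gr_M^\beta\subset U_\la\Gr_M^\beta$ for $\hgt(\beta)\leq m$;
\item $\dim V^\la(\la-\nu)=\dim\Sym(\fu)(\nu)$ for $\hgt(\nu)\leq m$.
\end{itemize}
The second condition holds because $V^\la$ agrees with the parabolic Verma module in
that range.

Let $\Q$ be the cone of $s_\la$. It is $U_\la$-equivariant. By Lemmas \ref{l:K}(b)
and \ref{l:inj}, $F_\nu(\Q)=0$ for $\hgt(\nu)\leq m$. It suffices to show that
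$\Q|_{\Gr_M^\beta}=0$ for $\hgt(\beta)\leq m$, and we do so by induction on
$\hgt(\beta)$.

The set $Y_\beta-\Gr_M^\beta$ lies in strata with $\beta'<\beta$. So $\Q$ vanishes on
it, by induction and equivariance. Hence all weight functors for $M$ vanish on
$\Q|_{\Gr_M^\beta}$. This complex is lisse along $\fL^+(M)$-orbits. If it were
non-zero, the weight functor at the lowest weight of an open orbit in its support
would be a non-zero fiber.
\end{proof}

\ssec{A uniform degree estimate}

\begin{prop}\label{p:est}
For a compact $\F\in\Whit_q(G)$ there is a constant $C$ such that, for all dominant
$\la\in\Lambda^\sharp$ and all dominant $\mu$, the complex
$\CHom(W^{\mu,!},\F\star V^\la)$ lies in degrees $\geq\epsilon|\la-\mu|-C$.
\end{prop}

\begin{proof}
Take $P=B$ and $\nu\in\Lambda^\sharp$; for other $\nu$ the fiber of $\K_\la$ at
$t^\nu$ vanishes. The fibers of $\K_\la$ satisfy parity vanishing
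\cite[Lemma 2.2]{Ly1}. So $H_T((\K_\la)_{t^\nu})$ is free over $H_T(\on{pt})$. By the
localization theorem it injects into the equivariant version of $F_\nu(\K_\la)$.

Both $F_\nu(\K_\la)$ and $F_\nu(\K)$ lie in one degree, so Lemma \ref{l:inj} also
holds equivariantly. Hence $H_T((\K_\la)_{t^\nu})\to H_T(\K_{t^\nu})$ is injective. A
complex and its equivariant cohomology have the same lowest degree. Lemma
\ref{l:K}(c) now shows that the fibers of $\IC^\la$ on $\Gr^\eta$, for $\eta$
dominant, lie in degrees
$$\geq2|\eta|+\epsilon|\la-\eta|.$$

Let $\F$ correspond to $\G$ under Corollary \ref{c:baby}. Up to a fixed shift, our
complex is $(\G\star\IC^\la)_{t^\mu}[2|\mu|]$. This fiber is the cohomology, over the
support of $\G$, of $\G$ tensored with a complex whose fibers are those of $\IC^\la$
on orbits $\Gr^\eta$. Here $|\eta|-|\mu|$ is bounded in terms of $\G$. Since $\G$ and
its support are fixed, the estimate follows.
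\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We compute the restrictions of $\Phi(\F)$ to strata, deduce full faithfulness, and
then match the irreducible objects.

\ssec{Calculation of fibers}

\sssec{}
Stratify $\Gr$ by the ind-schemes $\fL(N_P)\Gr_M^\theta$. For $\bA=\Whit_q(G)$ we get
categories $\bA_\theta$, functors $i^!_\theta,i^*_\theta,R_m,L_m$, and a filtration as
in Sect.~\ref{sss:filt}. Let
$$\phi:\bA_\theta\to\bB_\theta$$
be restriction to $\Gr_M^\theta$, shifted by $[\hgt(\theta)]$.

The functor $\phi$ is t-exact and fully faithful. Indeed, restriction identifies
$(\fL(N_P),\chi)$-equivariant sheaves on the stratum with sheaves on the closed part
of $\Gr_M^\theta$ where $\chi$ is trivial on stabilizers. In particular, for a
$G$-dominant $\mu$ it sends $i^!_{\bar\mu}W^{\mu,!*}$ to $W_M^{\mu,!*}$.

\sssec{}
For $g\in\Gr_M^\theta$, the set $g\ol O-\{g\}$ lies in strata $>\theta$. It follows
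that $\Phi$ preserves the condition of support in $\leq\theta$, and induces $\phi$ on
the top stratum. Applying this to $R_m\F\to\F\to L_m\F$, for $m=\hgt(\theta)$, gives
natural maps
$$\phi(i_\theta^!\F)\to i_\theta^!\Phi(\F),\qquad
i_\theta^*\Phi(\F)\to\phi(i_\theta^*\F).$$
Apply them to $\F\star V^\la$ and compose with the maps in Lemma \ref{l:dual}. With
$\theta'=\theta+\bar\la$, we obtain
$$b_\la:\phi(i^!_{\theta'}(\F\star V^\la))\to(i_\theta^!\Phi(\F))\star\e^\la,\qquad
a_\la:(i_\theta^*\Phi(\F))\star\e^\la\to\phi(i^*_{\theta'}(\F\star V^\la)).$$

\begin{thm}\label{t:fibers}
For a compact $\F$ and a fixed $\theta$, the maps $a_\la$ and $b_\la$ are
isomorphisms for all deep $\la\in\Lambda_P$.
\end{thm}

\begin{proof}
It suffices to test $b_\la$ on the fibers at $t^{\mu+\la}$, for $M$-dominant $\mu$
over $\theta$. By \eqref{e:fiber} and the definition of $s_\la$, the map on such a
fiber is, up to a shift,
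$$\Gamma(\Gr,\F\sot t^\mu\K_\la)\xrightarrow{\,s_\la\,}\Gamma(\Gr,\F\sot t^\mu\K).$$
The support of $\F$ lies in finitely many $\ol S{}^\nu$. The intersection
$\ol S{}^\nu\cap t^\mu\ol O$ is of finite type, and it is empty unless $\mu\leq\nu$.
Only finitely many of our $\mu$ satisfy this inequality. So Proposition \ref{p:stab}
applies to all of them at once.

By Proposition \ref{p:loc glob}, the left adjoint $i_\theta^*$ may be computed on
$\Y_M$. There it is Verdier dual to $i_\theta^!$. By Lemma \ref{l:dual}, $a_\la$ is
dual to a non-zero multiple of the map $b_\la$ for $\mathbb D\F$.
\end{proof}

\ssec{Full faithfulness}

\sssec{Step 1: reduction to induced objects}\label{sss:gen}
The irreducible $M_H$-module of highest weight $\eta$ is a summand of
$V^{\eta+\la}\otimes\e^{-\la}$ for all deep $\la$. Thus $\bD$ is compactly generated
by the objects $\ind(\F)\otimes\e^{-\la}$. Any two of them are summands of objects of
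this form with the same $\la$. So it suffices to show that
\begin{equation}\label{e:ff}
\CHom_\bD(\ind\F_1,\ind\F_2)\to\CHom_\bB(\Phi\F_1,\Phi\F_2)
\end{equation}
is an isomorphism for compact $\F_1,\F_2$.

\sssec{Step 2: the source}
The source of \eqref{e:ff} is $\CHom_\bA(\F_1,\F_2\star\CO(H/M_H))$. The maps
$\e^\la\to V^\la\to\e^\la$ define
$$\tau_\la:\CHom_\bA(\F_1\star V^\la,\F_2\star V^\la)\to
\CHom_\bD(\ind\F_1,\ind\F_2).$$
This map is induced by the matrix coefficient map
$V^\la\otimes(V^\la)^*\to\CO(H/M_H)$.

The space $H/M_H$ is the open orbit in a product of two opposite partial flag
varieties. By Borel--Weil, our map is the inclusion of the functions whose poles
along the boundary are bounded by $\la$. So its image contains any given
finite-dimensional submodule once $\la$ is deep. Since $\F_1$ is compact, every
cohomology class of the source of \eqref{e:ff} comes from $\tau_\la$ for all deep
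$\la$.

Let $\Theta_\la$ be the composite of $\tau_\la$ and \eqref{e:ff}. It remains to show,
for each $n$, that $H^n(\Theta_\la)$ is bijective for all deep $\la$.

\sssec{Step 3: comparison of subquotients}
Since $\Phi$ preserves supports, $\Theta_\la$ respects the filtrations \eqref{e:gr},
after shifting the index by $\hgt(\la)$. On the factor indexed by $\theta$ it is the
map
\begin{equation}\label{e:piece}
\CHom\bigl(i^*_{\theta'}(\F_1\star V^\la),i^!_{\theta'}(\F_2\star V^\la)\bigr)\to
\CHom(i^*_\theta\Phi\F_1,i^!_\theta\Phi\F_2),\qquad
f\mapsto b_\la\circ\phi(f)\circ a_\la.
\end{equation}
For fixed $\theta$ and deep $\la$ this is an isomorphism, by Theorem \ref{t:fibers}
and the full faithfulness of $\phi$.

\sssec{Step 4: convergence}
Both sides of \eqref{e:piece} vanish unless $\theta$ lies below one of finitely many
elements that do not depend on $\la$. Likewise, a dominant $\mu$ in the support of
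$\F_i\star V^\la$ satisfies $\mu\leq\la+\nu$ for one of finitely many $\nu$. If
$\bar\mu=\theta'$, this gives $|\la-\mu|\geq-c\cdot\hgt(\theta)-C$ for constants
$c>0$ and $C$.

Apply Proposition \ref{p:est} to $\F_2$ and to $\mathbb D\F_1$. We find that the
source of \eqref{e:piece} lies in degrees $\geq-2c\epsilon\cdot\hgt(\theta)-C'$, with
$C'$ independent of $\la$. By Step 3 the same bound holds for the target.

So there is a finite set of $\theta$, independent of $\la$, outside which both sides
lie in degrees $>n+1$. For deep $\la$, the map \eqref{e:piece} is an isomorphism on
that finite set. Both filtrations are complete and bounded above. Hence
$H^n(\Theta_\la)$ is bijective, and $\Phi^{\on{Hecke}}$ is fully faithful on compact
objects.

\ssec{Irreducible objects}\label{ss:irred}

\sssec{}
In this subsection $\F$ is a semisimple object of finite length in $\bA^\heartsuit$.
Convolution is t-exact \cite[Sect.~9.3]{GL}. By the decomposition theorem (see
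\cite{Mo} for D-modules), $\F\star V$ is again semisimple for every
finite-dimensional $V$.

\begin{lem}\label{l:ss}
The algebra $\Hom_\bD(\ind\F,\ind\F)$ is finite-dimensional and semisimple.
\end{lem}

\begin{proof}
Let $\mathsf E=\Hom(\F,\F\star\CO(H))$. It is the endomorphism algebra of the image
of $\F$ in $\bA\otimes_{\Rep(H)}\on{Vect}$, and $H$ acts on it. By Proposition
\ref{p:est}, $\Hom(\F,\F\star V^\la)=0$ for all but finitely many dominant $\la$. So
$\mathsf E$ is finite-dimensional.

Its radical $\mathfrak r$ is $H$-stable, so the inclusion of $\mathfrak r$ corresponds
to a map $f:\F\star\mathfrak r\to\F$. If $f\neq0$, semisimplicity gives a map $g$ such
that $fg$ is a non-zero idempotent. But $fg\in\mathfrak r\mathsf E=\mathfrak r$, which
is absurd. Thus $\mathsf E$ is semisimple.

Our algebra is $\mathsf E^{M_H}$. The trace form of $\mathsf E$ stays non-degenerate
on it, since $M_H$ is reductive. So it is semisimple as well.
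\end{proof}

\sssec{}
Let $L$ be an indecomposable summand of $\ind\F$, and put $\M=\Phi^{\on{Hecke}}(L)$.
It is non-zero by full faithfulness. By Theorem \ref{t:fibers}, all $i^!_\theta\M$ are
coconnective and all $i^*_\theta\M$ are connective.

Suppose that $H^0(i^!_\theta\M)\neq0$, and take $\la$ deep. The object
$H^0(i^!_{\theta'}(\F\star V^\la))$ comes from the irreducible summands
$W=W^{\mu+\la,!*}$ of $\F\star V^\la$ with $\bar\mu=\theta$. Since $b_\la$ is an
isomorphism, the map $\ind(W)\to L\otimes\e^\la$ is non-zero for one of them.

Both objects are summands of $\ind(\F\star V^\la)$. By Lemma \ref{l:ss},
$L\otimes\e^\la$ is a summand of $\ind(W)$. Therefore $\M$ is supported in
$\leq\theta$, and $i_\theta^!\M=W_M^{\mu,!*}$. The same argument with $a_\la$ applies
if $H^0(i^*_\theta\M)\neq0$.

Thus these two cohomology objects vanish except at the largest element of the support
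of $\M$. At a maximal element of the support they are non-zero, since there
$i^!_\theta\M=i_\theta^*\M$. This says that $\M=\M^{\mu,!*}$.

\sssec{}
Conversely, let $\mu$ be $M$-dominant. For deep $\la$ the coweight $\mu+\la$ is
$G$-dominant. The object $\Phi(W^{\mu+\la,!*})\star\e^{-\la}$ restricts to
$W_M^{\mu,!*}$ on its top stratum. By the above, it has $\M^{\mu,!*}$ as a summand.

The objects $L\otimes\e^{-\la}$ are compact. By Sect.~\ref{sss:gen} they generate
$\bD$, and they generate its connective part under colimits and extensions. We have
shown that their images are exactly the $\M^{\mu,!*}$. Together with full
faithfulness, this gives a t-exact equivalence $\bD\simeq\bB^\ren$.
\qed[Theorem \ref{t:main}]

\end{document}
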